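\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{\bf Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Sw}{\mathsf S}
\newcommand{\cc}{\mathfrak c}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
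\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The Cartan determinant and Leavitt path algebras]{The Cartan determinant and the classification of Leavitt path algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cartan determinant conjecture for split algebras in characteristic zero: such an algebra of finite global dimension has Cartan determinant one. We deduce that $\det(1-\mathsf A_Q)$ is a Morita invariant of the purely infinite simple Leavitt path algebra of a finite quiver $Q$ over any field of characteristic zero. Here, $\mathsf A_Q$ is the adjacency matrix. This completes the classification of these algebras and answers the algebraic Kirchberg--Phillips question in the negative. In particular, the Leavitt algebra $L_2$ is not isomorphic to its Cuntz splice.
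\end{abstract}

\maketitle

Let $k$ be a field and $Q$ a finite quiver without sinks. The Leavitt path algebra $L_k(Q)$ is closely tied to finite dimensional algebras. With its grading it describes the stable derived category of the radical square zero algebra of $Q$ \cite{cy}, where it appears as the endomorphism algebra of the injective Leavitt complex \cite{li}. The graded classification of Leavitt path algebras was recently obtained in \cite{bd}.

The central ungraded problem is the \emph{algebraic Kirchberg--Phillips question} \cite{aalp}: is a purely infinite simple algebra $L_k(Q)$ determined by $K_0$ and the class of the unit? By \cite{alps}, it is determined by these together with $\det(1-\mathsf A_Q)$, where $\mathsf A_Q$ is the adjacency matrix. What remains is to decide whether the sign of this determinant is an invariant. We reduce this to another question about a sign. The Cartan matrix $C_A$ of a finite dimensional algebra $A$ of finite global dimension has determinant $\pm1$ \cite{ei}, and the \emph{Cartan determinant conjecture} \cite{za} asserts that the determinant is $1$.

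We settle both questions in characteristic zero, the second one for split algebras. Here, $A$ is \emph{split} if $A/\rad A$ is a product of matrix algebras over $k$, which is automatic when $k$ is algebraically closed.

\begin{thmI}
Let $A$ be a split finite dimensional algebra of finite global dimension over a field of characteristic zero. Then $\det C_A=1$.
\end{thmI}

\begin{thmII}
Let $k$ be a field of characteristic zero, and let $Q$ and $Q'$ be finite quivers such that $L=L_k(Q)$ and $L'=L_k(Q')$ are purely infinite simple.
\begin{enumerate}
\item The rings $L$ and $L'$ are Morita equivalent if and only if $K_0(L)\cong K_0(L')$ and $\det(1-\mathsf A_Q)=\det(1-\mathsf A_{Q'})$.
\item They are isomorphic if and only if $(K_0(L),[L])\cong (K_0(L'),[L'])$ and $\det(1-\mathsf A_Q)=\det(1-\mathsf A_{Q'})$.
\end{enumerate}
In particular, the Leavitt algebra $L_2$ and its Cuntz splice $L_{2-}$ are not Morita equivalent.
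\end{thmII}

The Cartan determinant conjecture was known for global dimension two \cite{za}, for positively graded algebras \cite{wi}, for quasi-hereditary algebras \cite{bf} and for representation-finite algebras \cite{en,cg}, among other classes; see \cite{lsz} for its recent status. The algebras $L_2$ and $L_{2-}$ are homotopy equivalent \cite{cm}, and their $C^*$-completions are isomorphic \cite{ro}. They are not $*$-isomorphic over $\Z$ \cite{js}. Whether they are isomorphic over a field is recorded as open in \cite[Remark 5.5]{ra}. We do not treat non-split algebras or fields of positive characteristic.

For the proof of Theorem I, we may take $A$ over a $2$-adic field $E$. The bimodule $A$ has the same class in $K$-theory as $\bigoplus_i P_i\otimes S_i$, where the $P_i$ are the indecomposable projective left modules and the $S_i$ are the simple right modules. Applying Hochschild homology to this relation gives an element $\tau(A)\in E^\times$ with $\tau(A^{\op})=\tau(A)\det C_A$. We show that $\tau(A)$ vanishes in a $K(1)$-local form of topological Hochschild homology in which $-1$ does not vanish. To do so, we extend its image to an additive invariant of bimodules, which we compute on each $P_i\otimes S_i$. The extension evaluates diagrams of bimodules on a torus. It is inspired by the Lefschetz formulas and secondary traces of \cite{po,bn,cp}. The additional features are an integral structure and equivariance along the diagonal circle.

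For Theorem II, a Morita equivalence gives a ring which has both path algebras as corners. Its two corresponding quotients are finite dimensional algebras of finite global dimension, and Theorem I applies to them.

In Section \ref{s1}, we define $\tau(A)$. In Section \ref{s2}, we construct the additive invariant. In Section \ref{s3}, we show that it vanishes and prove Theorem I. In Section \ref{s4}, which uses only the statement of Theorem I, we prove Theorem II.

\section{The determinant loop of an algebra of finite global dimension}\label{s1}

In this section, we attach to an algebra of finite global dimension a loop in algebraic $K$-theory, and we relate it to the Cartan determinant.

In Sections \ref{s1}--\ref{s3}, $E$ is a finite extension of $\Q_2$ containing $\sqrt{-1}$. We denote by $\OO$ its ring of integers, by $G_E$ its absolute Galois group, by $\chi$ the $2$-adic cyclotomic character, and by $D$ the linear dual over $\OO$ or $E$. A subscript $E$ denotes extension of scalars. Colimits and tensor products of spectra are taken in the $\infty$-categorical sense, and $L_{K(1)}$ refers to the prime $2$.

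\subsection{Bimodules and their traces}

By an \emph{order} we mean an $\OO$-algebra $A$, finite and free over $\OO$, such that $A_E$ is split and of finite global dimension. It is \emph{basic} if $A=\OO e_1\oplus\dots\oplus\OO e_n\oplus\mathfrak r$, with orthogonal idempotents $e_i$ and a nilpotent ideal $\mathfrak r$. In this case we set $P_i=Ae_i$ and $S_i=e_iA/e_i\mathfrak r$.

For orders $A$ and $B$, let $\M_E(A,B)$ be the exact category of finite dimensional $A_E$-$B_E$-bimodules which are projective as left modules. Let $\M(A,B)$ be the category of $A$-$B$-bimodules $M$, finite and free over $\OO$, with $M_E\in\M_E(A,B)$. Set $\LL=\M(\OO,\OO)$. We write $MN$ for the tensor product of composable bimodules modulo torsion. For an $A$-$A$-bimodule $M$, we write $h(M)$ for $M/[A,M]$ modulo torsion. The same notation is used over $E$. For a cyclically composable family, $h(M_r\cdots M_0)$ is the image of $\bigotimes_i M_i$ in the cyclic tensor product over $E$. It therefore depends only on the cyclic order.

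The functor $M\mapsto M^\vee=\Hom_{A_E}(M,A_E)$ is an exact duality from $\M_E(A,B)$ to the $B_E$-$A_E$-bimodules which are projective as right modules. The next lemma collects known facts; compare \cite{ke,po}.

\begin{lem}\label{bimod}
\begin{enumerate}
\item Each object of $\M_E(A,B)$ has a finite resolution by projective bimodules, and a finite coresolution by objects of $\mathrm{add}(A_E\otimes DB_E)$.
\item The functor $h$ is exact on $\M_E(A,A)$. The formula $\langle m,f\rangle=\mathrm{Tr}_E(a\mapsto f(ma))$ defines a perfect pairing $h(M)\times h(M^\vee)\to E$, which is invariant under cyclic permutation of tensor factors.
\item If $A$ is basic, then $[A]=\sum_i[P_i\otimes S_i]$ in $K_0(\M_E(A,A))$, and $e_1,\dots,e_n$ is a basis of $h(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the subscript $E$. The algebra $A\otimes B^{\op}$ has finite global dimension. Resolving $M$, and dualizing a resolution of $M^\vee$, gives (1).

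For (2), set $A^!=\RHom_{A^e}(A,A^e)$. We have $DA\otimes^L_AA^!\simeq A$ and $DM\cong M^\vee\otimes_ADA$. Hence
\[D\HH_i(A,M)\cong\Ext^i_{A^e}(A,DM)\cong\HH_{-i}(A,M^\vee).\]
So $M$ and $M^\vee$ have no higher Hochschild homology, and both $h(M)$ and $h(M^\vee)$ are exact in $M$. By (1), perfectness may be checked on $M=A\otimes A$, where the pairing is the evaluation $A\times DA\to E$. For $M=M_1M_2$, the pairing of $m_1\otimes m_2$ with $f_2\otimes f_1$ is $\mathrm{Tr}(t_1t_2)$, where $t_i(a)=f_i(m_ia)$. This gives cyclic invariance.

By (1), $K_0(\M_E(A,A))$ is the Grothendieck group of all finite dimensional bimodules. The two sides in (3) have the same composition factors. By (2), it follows that $h(A)$ has rank $n$, so its surjection onto $h(A/\mathfrak r)$ is bijective.
\end{proof}

\subsection{\texorpdfstring{$K$}{K}-theory and topological Hochschild homology of lattices}

Let $\Lambda$ be the category of nonempty finite cyclically ordered sets, with the variance for which cyclic bar constructions are covariant. An element $j$ of $J\in\Lambda$ lies between two \emph{gaps} $j^-$ and $j^+$. A morphism $\varphi\colon I\to J$ has linearly ordered fibres, and it assigns to each gap $g$ of $J$ a gap $\varphi^*g$ of $I$. The category of pointed objects $(J,j)$ is $\Delta^{\op}$. The realization of a cyclic spectrum, with its circle action, is its left Kan extension along $\Lambda\to|\Lambda|\simeq BS^1$; see \cite[Appendix B]{ns}.

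Let $\C$ be an additive $\OO$-linear category with torsion-free morphism groups and an exact structure on $\C_E$. We call a sequence in $\C$ \emph{exact} if it is exact in $\C_E$, and a morphism an \emph{isogeny} if it is invertible in $\C_E$. Let $\Sw_q\C$ be the category of diagrams $\mathrm{Ar}[q]\to\C$ which lie in Waldhausen's category $\Sw_q\C_E$ after extension of scalars. Thus $\Sw_1\C=\C$, and $\Sw_2\C$ consists of the short exact sequences. More generally, let $\C^d_q$ be the category of diagrams $[q]\times\mathrm{Ar}[q]^d\to\C$ which become chains of isomorphisms in the $d$-fold iterate $\Sw_q\cdots\Sw_q\C_E$. All natural transformations are allowed as morphisms.

A \emph{$J$-cycle} $\cc$ consists of such a category $\C$ and biadditive functors $B_j\colon\C^{\op}\times\C\to\mathrm{Ab}$ for $j\in J$. Set
\[C(\cc)=\colim_{(x_g)}\ \bigotimes_{j\in J}HB_j(x_{j^-},x_{j^+}).\]
Here, $H$ denotes the Eilenberg--Mac Lane spectrum, and $(x_g)$ runs through the groupoid of families of objects indexed by the gaps. We obtain a $J$-cycle $\cc^d_q$ on $\C^d_q$ by letting $B_j(X,X')$ be the group of compatible families in $\prod_\delta B_j(X_\delta,X'_\delta)$. Define
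\[T(\cc)=\colim_d\Sigma^{-d}|C(\cc^d_\bullet)|,\qquad K(\C)=\colim_d\Sigma^{-d}\Sigma^\infty|(\C^d_\bullet)^{\simeq}|.\]
The colimits are over finite sets and injections, with the usual structure maps of the iterated $\Sw$-construction.

These constructions have the usual products; compare \cite[Section 6]{gh} and \cite[1.2]{hm}. To be precise, a \emph{multimorphism} from $J$-cycles $(\cc_i)$ to $\cc'$ consists of a functor $\Phi_g\colon\prod_i\C_i\to\C'$ for each gap $g$, additive and exact in each variable, and of natural multilinear maps
\[\prod_iB_{i,j}(x_i,y_i)\longrightarrow B'_j(\Phi_{j^-}(x),\Phi_{j^+}(y)).\]
Applying these data objectwise to diagrams gives maps $\bigotimes_iC((\cc_i)_q^{d_i})\to C((\cc')_q^{\sum d_i})$, and then $\bigotimes_iT(\cc_i)\to T(\cc')$. This is compatible with composition, permutations and natural isomorphisms of multimorphisms.

If all $B_j$ are $\Hom$, then composition makes $T(\cc)$ a cyclic spectrum in $J$. We denote its realization by $T(\C)$. If one $B_j$ is $B$ and the others are $\Hom$, then $T(\cc)$ is a simplicial spectrum in $(J,j)$, with realization $T(\C;B)$. Identity morphisms give a multiplicative map $K(\C)\to T(\C)$, which is equivariant for the trivial circle action on the source.

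\begin{lem}\label{props}
\begin{enumerate}
\item The spectrum $T(\C;B)$ is connective. Its group $\pi_0$ is the quotient of $\bigoplus_xB(x,x)$ by the relations $[x,ba]=[y,ab]$, for $a\colon x\to y$ and $b\in B(y,x)$, and by additivity for compatible families on short exact sequences.
\item We have $K(\M(A,B))\simeq K(\M_E(A,B))$. In particular, $K(\LL)\simeq K(E)$.
\item The spectra $T(\LL)$ and $T(\Sw_2\LL)$ are the topological Hochschild spectra \cite[1.2]{hm} of the Waldhausen category $\LL$, with split monomorphisms and isogenies, and of its category of cofibre sequences.
\end{enumerate}
\end{lem}

\begin{proof}
For $d\geq1$, the multisimplicial spectrum in question vanishes when one of its $\Sw$-degrees is zero. Its lowest homotopy group is thus generated in multidegree $(1,\dots,1)$, with relations from the adjacent degrees. This gives (1). For (2), the lattices in a given finite diagram over $E$ form a nonempty directed set, so Quillen's Theorem A applies in each multidegree.

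For (3), call a diagram \emph{strict} if its sequences are exact over $\OO$. It suffices to show that, in each $\Sw$-multidegree, the inclusion of the strict diagrams gives an equivalence after realizing the isogeny direction. For a diagram $X$ and $m\ge0$, set
\[X^m_{(i,j)}=\sum_{p\leq j}2^{m|p|}\,\mathrm{Im}(X_{(0,p)}\to X_{(i,j)}),\]
where $i,j,p$ are multi-indices and $|p|$ is the sum of the entries. This defines a linear endofunctor with a natural isogeny to the identity. Suppose that $2^m$ kills the torsion of every $X_{(0,p)}/\sum_{p'<p}X_{(0,p')}$, as it does for strict $X$. Lift bases of the torsion-free quotients of these modules. The lifts freely generate $X_E$, and their multiples by $2^{m|p|}$ generate $X^m$. So $X^m$ is strict. Since a natural isogeny induces a homotopy, the inclusion of the strict diagrams into those satisfying this torsion bound gives an equivalence. Now let $m$ tend to infinity.
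\end{proof}

By (3), the additivity theorem applies: the three face maps $T(\Sw_2\LL)\to T(\LL)$ satisfy $d_1\simeq d_0+d_2$, equivariantly. Set $\mathbf T=L_{K(1)}(T(\LL)^{hS^1})$. Taking homotopy fixed points in $K(\LL)\to T(\LL)$ gives a map
\[\ch\colon K(E)^{BS^1}\longrightarrow\mathbf T.\]
We view $E^\times=K_1(E)$ as the subgroup of \emph{constant} classes in $\pi_1(K(E)^{BS^1})$.

\begin{lem}\label{detect}
We have $\ch(-1)\neq0$ in $\pi_1\mathbf T$.
\end{lem}

\begin{proof}
By Lemma \ref{props}(3), $T(\LL)$ maps to the spectrum $T(\OO|E)$ of \cite{hm}, which is defined by bounded complexes over $\LL$ and rational quasi-isomorphisms. Let $\kappa$ be the residue field. By \cite[Section 1.5]{hm}, there is an equivariant cofibre sequence
\[\THH(\kappa)\longrightarrow\THH(\OO)\longrightarrow T(\OO|E).\]
The standing assumption of odd residue characteristic in \cite{hm} is not used for this sequence, which comes from the fibration and resolution theorems and d\'evissage \cite{du}. The spectrum $\THH(\kappa)^{hS^1}$ is a $K(\kappa)$-module, so it is $K(1)$-acyclic. It therefore suffices to detect $-1\in K_1(\OO)$ in $L_{K(1)}(\THH(\OO)^{hS^1})$.

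Let $\mathbb C_2$ be the completed algebraic closure of $E$, and $\mathbb C_2^\flat$ its tilt. By \cite[Section 6]{bms}, \cite{hn} and \cite[Section 2]{bcm}, we have
\[\pi_*L_{K(1)}(\THH(\OO_{\mathbb C_2})^{hS^1})=W(\mathbb C_2^\flat)[\beta^{\pm1}],\]
where $\beta$ is the image of a generator of $K_2(\OO_{\mathbb C_2};\Z_2)=\Z_2(1)$. In the homotopy fixed point spectral sequence of $G_E$, the image of $-1$ determines a class in $H^1(G_E,W(\mathbb C_2^\flat)\beta)$. By naturality this is its Kummer class, represented by $g\mapsto\frac{\chi(g)-1}2\beta$.

Suppose that this is the coboundary of $a\beta$. Then the unit $b=1-2a$ satisfies $\chi(g)g(b)=b$ for all $g$. Each Witt component of $b$ is thus fixed by an open subgroup. By the Ax--Sen--Tate theorem, it is a system of $2$-power roots inside one finite extension of $E$, and hence lies in $\overline{\mathbb F}_2$. So the inertia group fixes $b$. This is impossible, since $\chi$ is ramified.
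\end{proof}

\subsection{The determinant loop}

For a category $\mathcal X$ enriched in connective spectra, $K(\mathcal X)$ denotes the $K$-theory of its finitely generated projective modules, and $\tr\colon K(\mathcal X)\to\THH(\mathcal X)^{hS^1}$ denotes the Dennis trace. Objects give points of $K(\mathcal X)$, and isomorphisms between their formal direct sums give paths.

Let $\KK$ be the spectral category whose objects are the orders, with $\KK(B,A)=K(\M(A,B))$. The multi-exact functors $(M_i)\mapsto h(M_r\cdots M_0)$ give a map from its cyclic bar construction to the constant cyclic spectrum $K(\LL)$. We obtain an equivariant map
\[\lambda\colon\THH(\KK)\longrightarrow K(E).\]
The point $\lambda\tr[A]$ of $K(E)^{BS^1}$ is canonically the constant point $[h(A)]$.

Let $A$ be basic. We have $S_iP_j=\delta_{ij}\OO$. Together with Lemma \ref{bimod}(3), this shows that $(P_i)\colon\OO^{\oplus n}\to A$ is an isomorphism in the additive envelope of $\KK$.

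\begin{defi}
The isomorphism $(P_i)$ gives, under $\lambda\tr$, a path from $n[\OO]$ to $[h(A)]$. The basis $(e_i)$ of $h(A)$ gives a second such path. The first path followed by the inverse of the second is the \emph{determinant loop} $\mu(A)\in\pi_1(K(E)^{BS^1})$. Its restriction to the base point of $BS^1$ is denoted by $\tau(A)\in E^\times$.
\end{defi}

\begin{prop}\label{loop}
Let $A$ be a basic order.
\begin{enumerate}
\item We have $\tau(A^{\op})=\tau(A)\det C_{A_E}$.
\item After $2$-completion of $K(E)$, the class $\mu(A)$ equals the constant class $\tau(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
We make two observations. First, any other isomorphism $\OO^{\oplus n}\to A$ in $\KK$ differs from $(P_i)$ by some $g\in GL_n(\Z)$. Using it changes $\mu(A)$ by the constant $\det g$. Indeed, $K_1(K(E))=K_1(\Z)$ is generated by the transposition of two copies of $\OO$, and the map of spectra $\lambda\tr$ sends this loop to the transposition of $E^2$. A change of basis of $h(A)_E$ also changes $\mu(A)$ by a constant.

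Second, $\KK$ and $\lambda$ may be formed over $E$, by Lemma \ref{props}(2). They may equally be formed from the right projective bimodules. Indeed, by the resolution theorem both versions are equivalent to the one formed from the bimodules which are projective on each side.

For (1), passing to opposite algebras exchanges left and right. It reverses composition in $\KK$, and hence reverses the circle, while it preserves $h$ and the basis $(e_i)$. So $\tau(A^{\op})$ is computed on $A$ by using the inverse of $(e_iA)\colon A\to\OO^{\oplus n}$ in place of $(P_i)$. The composite of $(P_j)$ and $(e_iA)$ is the matrix $(\dim e_iA_Ee_j)$. The first observation gives (1).

For (2), write $\mu(A)=\tau(A)+\bar\mu$, where $\bar\mu$ lies in the reduced group of $BS^1$. The duality $M\mapsto M^\vee$ gives an equivalence $\KK\simeq\KK^{\op}$ which fixes the objects. By Lemma \ref{bimod}(2), $\lambda\tr$ intertwines it with $r^*D$, where $r$ reverses the circle and $D$ is the duality of $K(E)$. Hence $r^*D\mu(A)$ is the loop obtained from some other isomorphism $\OO^{\oplus n}\to A$ and some other basis. So $r^*D\bar\mu=\bar\mu$.

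The map $K(E)^\wedge_2\to L_{K(1)}K(E)$ is an isomorphism on homotopy groups in degrees at least two \cite{rw}. Its target is computed by Galois descent from $L_{K(1)}K(\bar E)=KU^\wedge_2$ \cite{th}. As $G_E$ has cohomological dimension two, the $2$-completed reduced group containing $\bar\mu$ is the continuous cohomology group $H^1(G_E,N)$, where
\[N=\widetilde{KU}{}^{-2}(BS^1;\Z_2)=(z-1)\Z_2[[z-1]]\,\beta.\]
Here, $g\in G_E$ acts by $z\mapsto z^{\chi(g)}$ and $\beta\mapsto\chi(g)\beta$. Both $D$ and $r^*$ invert $z$, and only $D$ changes the sign of $\beta$. So $r^*D=-1$, and $2\bar\mu=0$.

The $2$-torsion of $H^1(G_E,N)$ is a quotient of $(N/2)^{G_E}$. This group is zero. Indeed, $\mathbb F_2((z-1))$ is finite over $\mathbb F_2((f))$ for each nonzero series $f$ without constant term, whereas $G_E$ acts through an infinite group of automorphisms. Thus $\bar\mu=0$.
\end{proof}

\section{The determinant loop as an additive invariant of bimodules}\label{s2}

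In this section, we construct an additive invariant $\ell(F)\in\pi_1\mathbf T$ of bimodules whose value on the regular bimodule is $\ch\mu(A)$.

\subsection{The category of crossings and its evaluation map}

\begin{defi}
For $t=1,2$, the spectral category $\Sc_t$ has as objects the pairs $(A,F)$, where $A$ is an order and $F\in\Sw_t\M(A,A)$. A \emph{crossing} from $(B,G)$ to $(A,F)$ is a morphism of diagrams $u\colon MG\to FM'$ with $M,M'\in\M(A,B)$. We set
\[\Sc_t((B,G),(A,F))=T\bigl(\M(A,B);\ (M,M')\mapsto\Hom(MG,FM')\bigr).\]
Composition is defined in each simplicial degree by the multimorphism which multiplies bimodules and their morphisms, and which sends crossings $u\colon MG\to FM'$ and $v\colon NG_1\to GN'$ to $(uN')(Mv)\colon MNG_1\to FM'N'$.
\end{defi}

We often write $F$ for $(A,F)$. Taking $M=M'=A$ gives a spectral functor from the linear category $\Sw_t\M(A,A)$ to $\Sc_t$. Identity crossings give a spectral functor $\KK\to\Sc_1$ which sends $A$ to $(A,A)$.

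\begin{prop}\label{eval}
There are equivariant maps $Z\colon\THH(\Sc_t)\to T(\Sw_t\LL)$ with the following properties.
\begin{enumerate}
\item They commute with the three face maps from $t=2$ to $t=1$.
\item The restriction of $Z$ to $\THH(\Sw_t\M(A,A))$ is induced by $h$.
\item The restriction of $Z$ to $\THH(\KK)$ is $\lambda$ followed by $K(\LL)\to T(\LL)$.
\end{enumerate}
The identifications in (2) and (3) agree on the subcategory given by the identity of $(A,A)$.
\end{prop}

One may picture the bimodules $M$ as vertical circles on a torus, each crossed once by a diagonal circle which carries the objects $F$. The map $Z$ applies $h$ to the horizontal circles. The following lemma allows the crossings to be placed at different heights.

\begin{lem}\label{cofinal}
For $I\in\Lambda$, the functor $I/\Lambda\to(\Delta^{\op})^I$ which sends $\varphi\colon I\to J$ to $(J,\varphi(i))_{i\in I}$ is cofinal.
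\end{lem}

\begin{proof}
Fix pointed cyclic sets $(J_i,j_i)$. We must show that the category of morphisms $\varphi\colon I\to J$ equipped with pointed morphisms $(J_i,j_i)\to(J,\varphi(i))$ is weakly contractible. The objects for which the maps to $J$ are jointly surjective form a coreflective subcategory, so we may restrict to them.

Pass to universal covers, which are linearly ordered $\Z$-sets. Glue the covers of the $J_i$ to that of $I$ along the marked points. This gives a partially ordered $\Z$-set $\Pi$. Our subcategory is equivalent to the poset of total preorders on $\Pi$ induced by monotone maps $x\colon\Pi\to\mathbb R$ with $x(p+1)=x(p)+1$. Normalized to vanish at one point, these maps form a nonempty convex polytope. The preorders index the cells of its subdivision by the hyperplanes $x(p)=x(p')$, and the order between them is the face relation. So the nerve is contractible.
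\end{proof}

\begin{proof}[Proof of Proposition \ref{eval}]
\emph{Step 1: a model for $\THH(\Sc_t)$.} Write $\Sc_t(G,F)_{(J,j)}$ for the simplicial spectrum which defines $\Sc_t(G,F)$. For $\varphi\colon I\to J$ in $\Lambda$, set
\[\mathcal G(\varphi)=\bigoplus_{(F_g)}\ \bigotimes_{i\in I}\Sc_t(F_{i^-},F_{i^+})_{(J,\varphi(i))},\]
where the objects $F_g$ are indexed by the gaps of $I$.

Let $\mathcal I$ be the twisted arrow category of $\Lambda$. Its objects are morphisms $\alpha\colon I\to I'$. A morphism from $\alpha$ to $\alpha_1\colon I_1\to I_1'$ is a factorization of $\alpha$ as $I\to I_1\to I_1'\to I'$. Let $\mathcal J\to\mathcal I$ and $\mathcal J'\to\mathcal I$ be the cocartesian fibrations with fibres $I'/\Lambda$ and $(\Delta^{\op})^{I'}$, whose transition functors restrict along $I_1'\to I'$.

To an object $I\to I'\to J$ of $\mathcal J$, with composite $\varphi$, assign $\mathcal G(\varphi)$. This defines a functor. A morphism first composes the factors in each fibre of $I\to I_1$, inserting a unit for each empty fibre, and then applies $J\to J_1$. The factors to be composed have the same image in $I'$, and so lie in the same simplicial degree. The same rule defines a functor $\mathcal G'$ on $\mathcal J'$, in which the $i$-th factor is taken in the degree indexed by $\alpha(i)$. The functor $\mathcal G$ is its restriction along $\mathcal J\to\mathcal J'$.

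By Lemma \ref{cofinal}, $\mathcal G$ and $\mathcal G'$ have the same fibrewise colimits over $\mathcal I$. Since $\Delta^{\op}$ is sifted, the colimit at $\alpha$ is the $I$-th term of the cyclic bar construction of $\Sc_t$. The projection $\mathcal I\to\Lambda$, $\alpha\mapsto I$, is a cartesian fibration whose fibres have terminal objects. It is therefore cofinal after any base change \cite[Lemma 4.1.3.2]{lu}. We conclude that $\THH(\Sc_t)$, with its circle action, is the left Kan extension of $\mathcal G$ along
\[\mathcal J\xrightarrow{\ I\ }\Lambda\longrightarrow BS^1.\]

\emph{Step 2: evaluation.} Fix $\varphi$ and $(F_g)$. The $i$-th factor of $\mathcal G(\varphi)$ comes from a $J$-cycle. Its labels are bimodules $M_{i,g}$ for the gaps $g$ of $J$, morphisms $M_{i,j^-}\to M_{i,j^+}$ for $j\neq\varphi(i)$, and a crossing
\[M_{i,j^-}F_{i^-}\longrightarrow F_{i^+}M_{i,j^+}\qquad\text{for } j=\varphi(i).\]
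For a gap $g$ of $J$, list $I$ as $i_0<\dots<i_r$ starting from the gap $\varphi^*g$. Define the \emph{slice}
\[\Phi_g=h(M_{i_r,g}\cdots M_{i_0,g}F_{\varphi^*g})\in\Sw_t\LL.\]
For $j\in J$, the ordered fibre $\varphi^{-1}(j)$ runs from $\varphi^*j^-$ to $\varphi^*j^+$. Apply its crossings in this order, and apply the given morphisms to the other factors. This defines a map $\Phi_{j^-}\to\Phi_{j^+}$ which is multilinear in the labels. By Lemma \ref{bimod}(2), each slice is exact in each $M_{i,g}$. We thus have a multimorphism of $J$-cycles, and hence a map
\begin{equation}\label{row}
\mathcal G(\varphi)\longrightarrow T(\Sw_t\LL)_J.
\end{equation}

\emph{Step 3: naturality.} It suffices to check naturality of \eqref{row} on the labels. If adjacent elements of $J$ are merged, the composite of their maps of slices is the map given by the composed labels. This is the interchange law for tensor products. Inserting an element in $J$ inserts an identity. Composing adjacent factors over the same element of $J$, or inserting a unit factor, changes neither the slices nor the maps between them, by the definition of composition in $\Sc_t$. All identifications used here are the canonical ones between cyclic tensor products, so they are coherent.

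The morphisms $\varphi$ form a natural transformation between the functors $I,J\colon\mathcal J\to\Lambda$. It identifies their composites to $BS^1$. The left Kan extension of \eqref{row} therefore gives the equivariant map $Z$.

Property (1) is clear. In (2), all $M_{i,g}$ equal $A$ and the ordinary labels are identities. Then \eqref{row} is the map induced by $h$ in degree $I$, followed by $\varphi$. In (3), all $F_g$ are regular bimodules and all labels are identities. Then every slice is $h(M_{i_r}\cdots M_{i_0})$, and all maps between slices are identities. These two descriptions agree where both apply.
\end{proof}

\begin{rmk}\label{sub}
The construction may be restricted to $d=0$, without the isogeny direction, and to any system of bimodules, morphisms and crossings which contains the units and is closed under the compositions. If the chosen morphisms and crossings form only sets, we use $\Sigma^\infty_+$ in place of $H$. We obtain a spectral category mapping to $\Sc_1$, on which $Z$ is computed by the same slices.
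\end{rmk}

\subsection{The additive invariant}

Let $\pi_0\Sc_{t,\Q}$ be the homotopy category of $\Sc_t$, with morphism groups tensored by $\Q$. By Lemma \ref{props}(1), the morphisms from $(\OO,\OO)$ to $(A,F)$ in $\pi_0\Sc_{1,\Q}$ are generated by maps $P\to F_EP$, with $P$ a projective $A_E$-module. The Hattori--Stallings trace identifies this group with $h(F)_E$. So $F\mapsto h(F)_E$ is a representable functor on $\pi_0\Sc_{1,\Q}$. Applying it termwise, we obtain functors
\[\omega\colon\pi_0\Sc_{t,\Q}\longrightarrow\Sw_t\LL_E\qquad(t=1,2),\]
which commute with the face maps.

\begin{lem}\label{rational}
The functor $\omega$ is an equivalence. It induces an equivalence from $L_{K(1)}K(\Sc_t)$ to the $K(1)$-local direct sum $K$-theory of $\Sw_t\LL_E$.
\end{lem}

\begin{proof}
For objects $(\OO,N)$ and $(\OO,N')$, the group of crossings is $\Hom(M,M')\otimes\Hom(N,N')$. So $\omega$ restricts to an equivalence on these objects, given by the partial trace. It suffices to write the identity of any $(A,F)$ as a sum of morphisms which factor through them. We compute over $E$, since we may choose lattices and clear denominators.

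Set $V=A\otimes DA$. Adjunction gives $\Hom(MF,FV)=\Hom_A(MF,F)$, where the right side consists of morphisms of diagrams of left modules. This is exact in $M$, because $MF$ is a projective left module or a split exact sequence of such modules. Hence the identity crossing on $A$ extends step by step to a coresolution as in Lemma \ref{bimod}(1). By Lemma \ref{props}(1), the identity of $(A,F)$ is then a sum of classes $[V,u]$.

Set $N=(DA)F$. A crossing $u\colon A\otimes N\to F\otimes DA$ corresponds to a map $u_0\colon N\to F$ of diagrams of vector spaces. Let $v\colon N\to N\otimes DA$ be the right $A$-linear map adjoint to the identity of $N$. Let $w\colon A\otimes N\to F$ be the left $A$-linear extension of $u_0$. Then $[V,u]$ is the composite
\[(A,F)\xrightarrow{[DA,v]}(\OO,N)\xrightarrow{[A,w]}(A,F).\]
This proves the first statement.

For a connective $K(1)$-acyclic ring spectrum $R$, the map $K(R)\to K((\pi_0R)[\frac12])$ is a $K(1)$-equivalence \cite{lmmt}; see also \cite{bcm}. The endomorphism ring of a finite sum of objects of $\Sc_t$ receives a ring map from a product of copies of $H\OO$. It is therefore $K(1)$-acyclic, and inverting $2$ rationalizes it. The second statement follows by a filtered colimit.
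\end{proof}

\begin{defi}
The objects $(A,F)$ and $(\OO,h(F))$ have the same image under $\omega$. By Lemma \ref{rational}, this gives a path from $[(\OO,h(F))]$ to $[(A,F)]$ in $L_{K(1)}K(\Sc_t)$. By Proposition \ref{eval}(2), $Z\tr$ sends both ends to the point given by $h(F)$. The resulting loop is denoted by
\[\ell(F)\in\pi_1L_{K(1)}\bigl(T(\Sw_t\LL)^{hS^1}\bigr).\]
\end{defi}

By definition, $\ell$ vanishes on the objects $(\OO,N)$.

\begin{prop}\label{additive}
For each order $A$, the invariant $\ell$ induces a homomorphism $K_0(\M_E(A,A))\to\pi_1\mathbf T$. If $A$ is basic, then $\ell(A)=\ch\mu(A)$.
\end{prop}

\begin{proof}
A short exact sequence $F'\to F\to F''$ is an object of $\Sc_2$. By Proposition \ref{eval}(1), the three face maps send its loop to $\ell(F')$, $\ell(F)$ and $\ell(F'')$. Since $d_1\simeq d_0+d_2$, we have $\ell(F)=\ell(F')+\ell(F'')$. The case $F''=0$ shows that $\ell(F)$ depends only on $F_E$.

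Let $A$ be basic. The isomorphism $(P_i)$ of $\KK$ gives an isomorphism $(\OO,\OO)^{\oplus n}\to(A,A)$ in $\Sc_1$. Its image under $\omega$ is the basis $(e_i)$, since $e_i$ is the trace of the identity of $P_i$. So the path defining $\ell(A)$ is the inverse of the path given by this basis in $\LL$, followed by the path given by $(P_i)$. Proposition \ref{eval}(2) and (3) identify its image with $\ch\mu(A)$.
\end{proof}

\section{The Cartan determinant in characteristic zero}\label{s3}

In this section, we prove that $\ell$ vanishes on the regular bimodule, and we deduce Theorem I.

\subsection{Two rules for the additive invariant}

\begin{lem}\label{corner}
Let $e$ be an idempotent of an order $A$ such that $B=eAe$ is an order and $V=eA$ lies in $\M(B,A)$. Then $\ell(GV)=\ell(VG)$ for each $G\in\M(A,B)$.
\end{lem}

\begin{proof}
Set $V'=Ae$. We have $VV'=B$. The multiplication $m\colon V'V\to A$ becomes invertible on multiplying by $V$ on the left or by $V'$ on the right. Up to canonical isomorphism, the products of $V$ and $V'$, with the morphisms generated by $m$, form four posets:
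\[\{B\},\qquad\{V\},\qquad\{V'\},\qquad\{V'V\to A\}.\]
For $M$ and $M'$ in the same poset, there is a distinguished crossing between the appropriate objects among $(A,GV)$ and $(B,VG)$. It is obtained by applying $m$ to the left of $G$ when needed, and the canonical isomorphisms otherwise. These crossings are closed under the compositions.

By Remark \ref{sub}, we obtain a spectral category $\Sc'\to\Sc_1$ on these two objects. Its mapping spectra are $\Sigma^\infty_+$ of the nerves of the four posets, which are contractible. So $V'$ is an isomorphism from $(B,VG)$ to $(A,GV)$ in $\Sc'$.

Every slice for $\Sc'$ has the form $h(GU)$, where $U$ is a product canonically isomorphic to $V$. Every map between slices is induced by the canonical isomorphism between two such products. Hence $Z$ on $\Sc'$ factors through the cyclic nerve of the contractible groupoid of lattices identified with $h(GV)$. It follows that $Z\tr$ sends the path given by $V'$ to the path given by the canonical isomorphism $h(VG)\cong h(GV)$.

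The map $\omega(V')$ is the same isomorphism. Indeed, it sends the trace of $x\in eG$ to the trace of $x\in e(GV)e=eG$. So the two loops coincide.
\end{proof}

\begin{lem}\label{null}
Let $P\in\M(A,\OO)$ and $S\in\M(\OO,A)$ satisfy $SP=0$. Then $\ell(P\otimes S)=0$.
\end{lem}

\begin{proof}
Set $F=P\otimes S$. Apply Remark \ref{sub} to the single object $(A,F)$ and the bimodules $A$ and $P\otimes N\otimes DP$ for $N\in\LL$, with all morphisms and crossings. We obtain a connective ring spectrum $R$ mapping to $\Sc_1(F,F)$. All slices vanish, since $SP=0$. So $Z$ on $\THH(R)$ factors through $T$ of the zero category.

Consider the action map $a\colon A\to P\otimes DP=\End_\OO(P)$ and the evaluation $b\colon\End_\OO(P)F\to F$. The identity crossing is $b\circ(aF)$. Thus in $\pi_0R$ we have
\[1=[A,b\circ(aF)]=[P\otimes DP,(Fa)\circ b]=0,\]
since $F(P\otimes DP)=0$. So $R=0$. The path defining $\ell(F)$ therefore comes from the contractible space $K(R)$, and its image under $Z\tr$ is the trivial loop.
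\end{proof}

\subsection{The proof of Theorem I}

\begin{prop}\label{vanish}
For each basic order $A$, we have $\ch\tau(A)=0$.
\end{prop}

\begin{proof}
The spectrum $\mathbf T$ is $2$-complete. By Propositions \ref{loop}(2) and \ref{additive} and Lemma \ref{bimod}(3), we have
\[\ch\tau(A)=\ch\mu(A)=\ell(A)=\sum_i\ell(P_i\otimes S_i).\]
Fix $i$, and consider the order $A'=\left(\begin{smallmatrix}\OO&S_i\\0&A\end{smallmatrix}\right)$. Let $e$ be the unit of the corner $A$, and set $f=1-e$ and $P=A'e_i$. There is an exact sequence of right $A'$-modules
\[0\longrightarrow S_i\longrightarrow fA'\longrightarrow S\longrightarrow0\]
with $SP=0$. Lemma \ref{null} gives $\ell(P\otimes S)=0$. Lemma \ref{corner} for $f$ gives $\ell(P\otimes fA')=\ell(fP)=0$, since $fA'f=\OO$. By additivity, $\ell(P\otimes S_i)=0$. Finally, Lemma \ref{corner} for $e$ gives $\ell(P_i\otimes S_i)=\ell(P\otimes S_i)=0$.
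\end{proof}

\begin{proof}[Proof of Theorem I]
We may assume that the algebra is basic. Choose a basis consisting of a complete set of primitive orthogonal idempotents $e_i$ and bases of the spaces $e_i(\rad A)e_j$. The structure constants lie in a finitely generated field of characteristic zero, which embeds in a field $E$ as above. For split algebras, extension of the base field changes neither the global dimension nor the Cartan matrix. So we may work over $E$. Multiplying the basis elements of the radical by a large power of $2$ makes the structure constants integral. The algebra is then $A_E$ for a basic order $A$.

Proposition \ref{vanish} applies to $A$ and to $A^{\op}$. By Proposition \ref{loop}(1), we obtain $\ch(\det C_{A_E})=0$. Since $\det C_{A_E}=\pm1$, Lemma \ref{detect} gives $\det C_{A_E}=1$.
\end{proof}

\section{The determinant as a Morita invariant of Leavitt path algebras}\label{s4}

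In this section, we lift a Morita equivalence of Leavitt path algebras to bimodules over the path algebras, and we deduce Theorem II from Theorem I.

Until the final proof, $Q$ and $Q'$ are finite strongly connected quivers which contain a cycle but are not a single cycle. We compose paths from left to right, as in \cite{aas}. The Cuntz--Krieger relations in $L=L_k(Q)$ then read $\alpha^*\beta=\delta_{\alpha,\beta}e_{t(\alpha)}$ and $\sum_{s(\alpha)=i}\alpha\alpha^*=e_i$. Let $R=kQ\subseteq L$ be the path algebra and $J$ its arrow ideal. We use $L'$, $R'$ and $J'$ for $Q'$.

\subsection{Lifting a Morita equivalence}

An \emph{almost $L$-module} is a left $L$-module in the $k$-linear abelian category of vector spaces modulo finite dimensional ones; compare \cite{ef}. A morphism is thus a linear map, taken modulo maps of finite rank, which commutes with each generator of $L$ up to finite rank.

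The subspace $R\subseteq L$ is an almost submodule. It is also a quotient of $L$. To see this, choose a special arrow starting at each vertex. By \cite[Theorem 1]{aajz}, $L$ has a basis of the elements $pq^*$, where the paths $p$ and $q$ have the same target and do not end in the same special arrow. The projection $L\to R$ which kills the basis elements with $q$ nontrivial commutes with each generator on all but finitely many basis elements.

\begin{lem}\label{almost}
\begin{enumerate}
\item Each morphism $R\to L$ of almost modules has image in $RV$ for some finite dimensional subspace $V\subseteq L$.
\item Each nonzero quotient of $L^m$ receives a nonzero morphism from $R$.
\item If $Y$ is a nonzero almost submodule of $R$, then $R$ is a quotient of some $Y^m$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), represent the morphism by a linear map $f$. Choose $V$ containing all $f(e_i)$ and all $f(\alpha p)-\alpha f(p)$, and use induction on the length of paths.

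For (2), it suffices to show that a morphism $f\colon L\to Y$ has finite rank if $f(Ra)$ is finite dimensional for every $a\in L$. For some $r$, each vertex $i$ is the target of two distinct paths $p_{i,1}$ and $p_{i,2}$ of length $r$. The elements $y_b=\sum_ip_{i,b}$ satisfy $y_a^*y_b=\delta_{a,b}$. So $(y_1,y_2)$ is represented by a linear map $y\colon Y^2\to Y$ with finite dimensional kernel. There is a finite dimensional $V\subseteq Y$ with $y(f(X)^2)\subseteq f(X)+V$ for every finitely generated $R$-submodule $X\subseteq L$. Hence $\dim f(X)\leq\dim V+\dim\ker y$. This bound is uniform in $X$, so $f$ has finite rank.

For (3), represent $Y$ by an infinite dimensional subspace of $R$. Choose $r$ with $\alpha Y\subseteq Y+R_{\leq r}$ for all arrows $\alpha$, and choose $y\in Y$ of degree greater than $r$. Let $w$ be a path occurring in its top degree part $y_0$, and let $i=s(w)$. For each path $p$ ending at $i$, induction gives an element of $Y$ with top degree part $py_0$. Define $\rho_w\colon R\to Re_i$ by sending $pw$ to $p$ and all other paths to zero. This is a morphism of almost modules, and induction on degree shows that $\rho_w(Y)=Re_i$. For a path $w'$ from any vertex $j$ to $i$, the morphism $\rho_{w'}$ maps $Re_i$ onto $Re_j$.
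\end{proof}

A \emph{lattice} in a finitely generated projective right $L$-module $Y$ is a finitely generated projective $R$-submodule $P$ such that $P\otimes_RL\to Y$ is bijective. Lattices exist, because $Y$ is a sum of modules $e_iL$ \cite{amp}. Each $a\in L$ satisfies $aJ^s\subseteq R$ for large $s$. So each finitely generated $R$-submodule $V\subseteq Y$ satisfies $VJ^s\subseteq P$ for large $s$.

The Cuntz--Krieger relations say that $(R/J)\otimes^L_RL=0$. Since $R$ is hereditary, each submodule between $PJ^s$ and $P$ is therefore a lattice. These facts also show that a finite dimensional right $R$-module $V$ satisfies $V\otimes_RL=0$ exactly when it is \emph{nilpotent}, that is, killed by a power of $J$.

\begin{prop}\label{lift}
Each invertible $k$-central $L'$-$L$-bimodule $U$ contains a lattice $M$ which is an $R'$-$R$-subbimodule.
\end{prop}

\begin{proof}
Write $U=\varepsilon L^m$ for an idempotent matrix $\varepsilon$. The Morita equivalence extends to almost modules by $Y\mapsto\varepsilon Y^m$. It sends $R\subseteq L$ to $X=\varepsilon R^m\subseteq U$.

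The almost module $R'$ is a quotient of $L'$, and hence of a power of $U$. By Lemma \ref{almost}(2), there is a nonzero morphism $X\to R'$. By Lemma \ref{almost}(3) for $Q'$, the almost module $R'$ is a quotient of a power of $X$. For $u\in U$, compose this quotient map with $R'\to U$, $a\mapsto au$. Lemma \ref{almost}(1) shows that $R'u\subseteq\varepsilon(RV)^m$ for some finite dimensional $V\subseteq L$. Thus $R'uJ^s\subseteq\varepsilon R^m$ for large $s$.

Apply this to generators of a lattice $P\subseteq U$. We obtain $R'PJ^s\subseteq P$ for large $s$, and we take $M=R'PJ^s$.
\end{proof}

\subsection{Pairs of lattices}

Fix $U$ as above. Choose $M\subseteq U$ and $N\subseteq U^{-1}$ by Proposition \ref{lift}. Replacing them by $MJ^s$ and $NJ'^s$, we may assume that $NM\subseteq R$ and $MN\subseteq R'$.

A \emph{pair} $X=(P,P')$ consists of a finitely generated projective right $L$-module $Y$, a lattice $P\subseteq Y$ and a lattice $P'\subseteq Y\otimes_LU^{-1}$, such that $PN\subseteq P'$ and $P'M\subseteq P$. Morphisms are the $L$-linear maps which preserve both lattices. We have the pairs $\iota(P)=(P,PN)$ and $\iota'(P')=(P'M,P')$, and
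\begin{equation}\label{adj}
\Hom(\iota(R),X)=P,\qquad\Hom(\iota'(R'),X)=P'.
\end{equation}

Set $\bar X=P'/PN$, which is a finite dimensional $R'$-module. A morphism $X_1\to X$ factors through $\mathrm{add}\,\iota(R)$ if and only if it factors through $\iota(P)\subseteq X$, that is, if and only if $\bar X_1\to\bar X$ is zero. So $X\mapsto\bar X$ is faithful on the quotient category by $\mathrm{add}\,\iota(R)$. We write $\underline{\Hom}$ and $\underline{\End}$ for morphisms in this quotient.

Set $X_0=\iota'(R')$. Let $X_{j+1}\subseteq X_j$ be the pair with the same first lattice and with
\[\bar X_{j+1}=(\rad\underline{\End}\,X_j)\,\bar X_j.\]
Then $\bar X_r=0$ for some $r$. From now on, $X=(P,P')$ denotes $\iota(R)\oplus X_0\oplus\dots\oplus X_r$. The next argument is that of Iyama \cite{iy}, in the form given by Ringel \cite{ri}.

\begin{lem}\label{gldim}
The finite dimensional algebra $B=\underline{\End}\,X$ has finite global dimension.
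\end{lem}

\begin{proof}
We work in the idempotent completion of the quotient category. Let $Z$ be an indecomposable summand of $X$. Its \emph{level} is the largest $j$ such that $Z$ is a summand of $X_j$. An idempotent of $X_j$ defining $Z$ restricts to $X_{j+1}$, where it defines a summand $Z'$ with a monomorphism $Z'\to Z$. Every radical morphism $X_j\to Z$ factors through $Z'$.

Let $i>j$. Then $\bar X_i$ is the sum of the images of morphisms $X_j\to X_i$, and every composite $X_j\to X_i\to Z$ is radical. So every morphism $X_i\to Z$ factors through $Z'$ as well.

The cokernel of $\underline{\Hom}(X,Z')\to\underline{\Hom}(X,Z)$ has projective dimension at most one. By the above, it contains the simple module of $Z$ once, and its other composition factors have smaller level. Induction on the level shows that each simple module has finite projective dimension.
\end{proof}

\begin{prop}\label{invariant}
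Let $k$ be algebraically closed of characteristic zero. If $L$ and $L'$ are Morita equivalent over $k$, then $\det(1-\mathsf A_Q)=\det(1-\mathsf A_{Q'})$.
\end{prop}

\begin{proof}
Set $\Gamma=\End X$, and let $e$ and $e'$ be the projections onto $\iota(R)$ and $X_0$. Then $e\Gamma e=R$, $e'\Gamma e'=R'$ and $\Gamma/\Gamma e\Gamma=B$. The ideal $\Gamma e\Gamma=\Hom(X,\iota(P))$ is a finitely generated projective right module. Hence $\Ext_B$ and $\Ext_\Gamma$ agree on right $B$-modules. By symmetry, $B'=\Gamma/\Gamma e'\Gamma$ is finite dimensional and has the same property.

Let $Y$ be the $L$-module underlying $X$. For a right $\Gamma$-module $V$, \eqref{adj} gives
\[Ve\otimes_RL=V\otimes_\Gamma Y,\qquad Ve'\otimes_{R'}L'=V\otimes_\Gamma Y\otimes_LU^{-1}.\]
So for finite dimensional $V$, the module $Ve$ is nilpotent if and only if $Ve'$ is. Let $\mathcal N$ be the Serre subcategory of these modules $V$.

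For each vertex $i$ of $Q$, define $V_i$ by the projective resolution
\begin{equation}\label{res}
0\longrightarrow\Hom(X,\iota(e_iJ))\longrightarrow\Hom(X,\iota(e_iR))\longrightarrow V_i\longrightarrow0.
\end{equation}
It embeds in $\Hom_R(P,e_iR/e_iJ)\oplus\Hom_{R'}(P',e_iN/e_iJN)$, so it is finite dimensional. Moreover, $V_ie$ is the simple module $e_iR/e_iJ$. A simple $\Gamma$-module $V$ with $Ve\neq0$ is determined by the simple $R$-module $Ve$. Hence the simple objects of $\mathcal N$ are the simple $B$-modules together with one composition factor of each $V_i$, and the remaining factors of $V_i$ are $B$-modules. In particular, the $V_i$ and the simple $B$-modules form a basis of $K_0(\mathcal N)$.

By \eqref{res} and Lemma \ref{gldim}, each object of $\mathcal N$ has a finite resolution by finitely generated projective $\Gamma$-modules. The simple $B'$-modules lie in $\mathcal N$, so $B'$ also has finite global dimension.

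Let $\delta$ be the determinant of the Euler form $\sum_j(-1)^j\dim\Ext^j_\Gamma$ on $K_0(\mathcal N)$. It does not depend on the basis. By \eqref{res}, the form vanishes on $(V_i,V)$ for each $B$-module $V$, and its value on $(V_i,V_j)$ is the $(i,j)$ entry of $1-\mathsf A_Q$. Therefore $\delta=\det(1-\mathsf A_Q)/\det C_B$. The same computation with $e'$ gives $\delta=\det(1-\mathsf A_{Q'})/\det C_{B'}$. By Theorem I, both Cartan determinants are $1$.
\end{proof}

\begin{proof}[Proof of Theorem II]
The conditions are sufficient by \cite[Theorem 1.25 and Section 2]{alps}. The conditions on $K_0$ are clearly necessary. It remains to show that a Morita equivalence of rings preserves the determinant.

Removing a source changes neither the Morita class nor $\det(1-\mathsf A_Q)$ \cite{alps}. By the graph criterion for pure infinite simplicity \cite{aas}, repeated removal leaves a strongly connected quiver which contains a cycle but is not a single cycle. Both algebras have centre $k$, so the equivalence induces an automorphism of $k$. This automorphism extends to $L$ by fixing the generators. Twisting by it, we may assume that the equivalence is $k$-linear. We now extend scalars to the algebraic closure and apply Proposition \ref{invariant}.

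Finally, $L_2$ and $L_{2-}$ are given by the adjacency matrices
\[(2)\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.\]
Both have trivial $K_0$, and their determinants $\det(1-\mathsf A)$ are $-1$ and $1$.
\end{proof}

\end{document}
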